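# Short Rational Generating Functions for Integer Projections: The Dependence on the Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P\subset\mathbb R^d$ be a rational polyhedron, let $T$ be an integer linear map with $n$-dimensional kernel, and let $L$ be the input size. We compute the generating function of $T(P\cap\mathbb Z^d)$ in time $L^{d^{O(1)}2^n}$, with at most $d2^n$ binomials in each denominator. In the theorem of Barvinok and Woods, both the degree of the polynomial and the number of binomials are $d^{O(d)}$. Under the Satisfiability Hypothesis, the base 2 in our degree cannot be lowered, and the best degree for the Frobenius problem with $d$ generators is $2^{\Theta(d)}$. We also prove that the Frobenius problem is W[1]-hard with parameter $d$.

## 1. Introduction and Main Results

We begin with a classical example.

**(1.1) The Frobenius Problem.** Let $S\subset\mathbb Z_+$ be the semigroup generated by coprime positive integers $a_1,\dots,a_d$. The positive integers outside $S$ are its *gaps*, and the largest gap is the *Frobenius number*. For fixed $d$, Kannan [K92] finds the Frobenius number in polynomial time. Barvinok and Woods [BW03] compute $\sum_{v\in S}x^v$, and hence the number of gaps, in polynomial time. They estimate the degree of their polynomial as $d^{O(d)}$. How large does this degree have to be?

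**(1.2) Definitions.** The *input size* $L$ is the number of bits in the input. Rational polyhedra are given by linear inequalities with integer coefficients. We assume $L\ge d\ge 2$. For $S\subset\mathbb Z^k$ let $f(S;\mathbf x)=\sum_{v\in S}\mathbf x^v$. To compute $f(S;\mathbf x)$ *with $s$ binomials* is to write it as
$$\sum_{i\in I}\alpha_i\frac{\mathbf x^{p_i}}{(1-\mathbf x^{b_{i1}})\cdots(1-\mathbf x^{b_{is_i}})},$$
where $s_i\le s$, $\alpha_i\in\mathbb Q$, $p_i,b_{ij}\in\mathbb Z^k$ and $b_{ij}\neq0$. All constants implied by $O(\cdot)$ are absolute, so our bounds are uniform in $d$.

**(1.3) Theorem.** *For the semigroup $S$ generated by $a_1,\dots,a_d$, one can compute $f(S;x)$ with $d2^{d-1}$ binomials in time $L^{d^{O(1)}2^d}$.*

This is a special case of our main result.

**(1.4) Theorem.** *Let $P\subset\mathbb R^d$ be a rational polyhedron and let $T:\mathbb R^d\to\mathbb R^k$ be a linear map with an integer matrix, such that $T(P)$ contains no straight line. Let $n=\dim\ker T$ and $S=T(P\cap\mathbb Z^d)$. Then $f(S;\mathbf x)$ can be computed with $d2^n$ binomials in time*
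$$L^{d^{O(1)}2^n}.$$

For polytopes and fixed $d$, polynomial time is Theorem 1.7 of [BW03], where the number of binomials is estimated as $d^{O(d)}$. That proof removes one dimension of the kernel at a time. When $j$ dimensions remain, it multiplies the bound on the number of binomials by about twice the flatness constant of $\mathbb R^j$. This constant is at least $j$, so better flatness bounds cannot bring the estimate below $n!$.

Nguyen and Pak [NP16] extended the theorem to unbounded polyhedra by reducing to the bounded case, through a decomposition into $L^{O(d!)}$ pieces. We know of no earlier bound of the form $2^{O(d)}$ on either the degree or the number of binomials.

Our degree is close to the best possible. The *Satisfiability Hypothesis* (SH) of Stearns and Hunt [SH90] says that for no $\epsilon>0$ can 3-SAT, with $N$ variables and clauses in total, be decided in time $O(2^{N^{1-\epsilon}})$. It is weaker than the Exponential Time Hypothesis and is unaffected by the recently reported refutations of the latter; see [MIT26] and [Mo26].

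**(1.5) Theorem.** *Consider two problems, in which any number of binomials is allowed.*

*(A) Given a rational polytope $P\subset\mathbb R^d$, compute $f(S;x)$ for the projection $S$ of $P\cap\mathbb Z^d$ onto the first coordinate.*

*(B) Given coprime $a_1,\dots,a_d$, compute a specified one of the following: the Frobenius number, the number of gaps, or $f(S;x)$.*

*Then the following hold.*

1. *Under SH, there is no $\epsilon>0$ for which (A) can be solved in time $L^{O(2^{(1-\epsilon)d})}$, and there is a $\delta>0$ for which (B) cannot be solved in time $L^{O(2^{\delta d})}$.*
2. *Unless $\mathrm{FPT}=\mathrm W[1]$, neither problem can be solved in time $F(d)L^{O(1)}$ with $F$ computable.*

Thus, under SH, the best degree in Theorem 1.4 is $2^{(1+o(1))d}$ in the worst case. Problem (B) was known to be hard when $d$ is unrestricted [RA96], [Ma16], [R26]. We do not prove that the number of binomials in Theorem 1.4 is optimal; see Section 8.

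Theorem 1.4 comes from a geometric statement. We write $[S]$ for the indicator function of $S$.

**(1.6) Theorem.** *Let $P\subset\mathbb R^k\times\mathbb R^n$ be a rational polytope, with $n\ge1$ and $d=k+n$. Let $S$ be the projection of $P\cap\mathbb Z^d$ onto $\mathbb Z^k$. In time $L^{d^{O(1)}2^n}$ one can construct rational polytopes $Q_\alpha\subset\mathbb R^k\times(\mathbb R^n)^{r_\alpha}$, with $1\le r_\alpha\le 2^n$ and each of input size $L^{d^{O(1)}}$, such that for all $v\in\mathbb Z^k$*
$$[S](v)=\sum_\alpha(-1)^{r_\alpha-1}\,\bigl|\{z\in(\mathbb Z^n)^{r_\alpha}:\ (v,z)\in Q_\alpha\}\bigr|.$$

**(1.7) Example: $n=1$.** The number of integer points in an interval, minus the number of pairs of adjacent integer points in it, is 1 if the interval contains an integer and 0 otherwise. For two generators, this count gives the familiar formula $f(S;x)=(1-x^{a_1a_2})/\bigl((1-x^{a_1})(1-x^{a_2})\bigr)$.

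Several earlier ideas enter the proof.

- Alternating sums over lattice-free configurations appear in the work of Bayer and Sturmfels [BS98] and of Scarf and Woods [SW06]. Those sums may have exponentially many terms.
- The number $2^n$ comes from the parity argument of Doignon, Bell and Scarf; see Section 16.5 of [Sc86]. We use it in Section 4.
- Short lists of flat directions for parametric polytopes are due to Kannan [K92] and to Eisenbrand and Shmonin [ES08]. We prove a quantitative version in Section 3.

The new step is in Section 5. A recursion on flat directions normally spends a new integer variable on locating each slice. We locate all slices, at all depths, relative to one set of at most $2^n$ integer points. The upper bounds are proved in Section 6 and the lower bounds in Section 7.

## 2. Operations with Polyhedra and Generating Functions

In this section we record three standard tools, with their dependence on the dimension. We also use freely that linear programming takes polynomial time, and that integer programming in $p$ variables takes $p^{O(p)}$ times polynomial time [K87].

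**(2.1) Theorem** ([B94]; Theorem 4.4 of [BP99]). *Let $Q\subset\mathbb R^D$ be a rational polyhedron of input size $M$ containing no straight line. Then $f(Q\cap\mathbb Z^D;\mathbf x)$ can be computed with $D$ binomials in time $M^{O(D\log 2D)}$.*

The exponent is read off the algorithm. The duals of the tangent cones are triangulated into $M^{O(D)}$ simplicial cones of index $2^{O(M)}$. One step, at cost $D^{O(D)}M^{O(1)}$, replaces a cone of index $\Delta>1$ by at most $D$ cones of index at most $\Delta^{1-1/D}$. The recursion therefore has depth $O(D\log M)$.

**(2.2) Theorem** (Theorem 2.6 of [BW03]). *Suppose a Laurent polynomial is given with $s$ binomials. The result of setting some of its variables equal to 1 can be computed with $s$ binomials, in time $2^{O(s)}$ times a polynomial in the input size.*

Here too the dependence on $s$ comes from the proof. Each fraction is replaced by a Taylor coefficient, which is a monomial times a polynomial of degree at most $s$ in at most $s$ expressions $(1-\mathbf x^b)^{-1}$. Such a polynomial has at most $4^s$ terms.

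**(2.3) Lemma.** *Let $Q\subset\mathbb R^D$ be a rational polytope, and let $H$ affine functions with integer coefficients be given. One can partition the integer points of $Q$ among at most $(2H+1)^D$ rational polytopes, called cells, on each of which every function has a constant sign. The time is $(2H+1)^D$ times a polynomial in the input size.*

*Proof.* Take the functions $g$ one at a time. Split each current cell by the conditions $g\le-1$, $g=0$ and $g\ge1$, and discard the empty polytopes. Distinct cells have distinct sign vectors. The number of sign vectors of $H$ affine functions on $\mathbb R^D$ is at most $\sum_{i\le D}2^i\binom Hi\le(2H+1)^D$. ∎

## 3. Lattice Width and Its Certificates

The goal of this section is to recognize flat polytopes by linear conditions on their right-hand sides.

**(3.1) Definitions.** For a non-empty compact convex set $K\subset\mathbb R^p$, let $\operatorname{width}(K,\xi)=\max_K\langle\xi,\cdot\rangle-\min_K\langle\xi,\cdot\rangle$. The *lattice width* of $K$ is the minimum of this quantity over non-zero $\xi\in\mathbb Z^p$. We put $\omega=n^3$. By the flatness theorem (Section VII.8 of [B02]), if $1\le p\le n$ and $K$ contains no integer point, then its lattice width is at most $\omega$.

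The *size* of a rational vector or affine function is the number of bits in the largest integer that appears when its coefficients are written over a common denominator.

**(3.2) Lemma.** *If $1\le p\le n$ and $K\subset\mathbb R^p$ has lattice width greater than $3\omega$, then some integer point of $K$ is the midpoint of two other integer points of $K$.*

*Proof.* By the flatness theorem, $K$ meets each of the $3^p$ cosets of $3\mathbb Z^p$ in $\mathbb Z^p$. Since $3^p>2^p$, two distinct integer points of $K$ are congruent modulo 2. ∎

Let $a_1,\dots,a_m\in\mathbb Z^p$, where $1\le p\le n$. For $\beta\in\mathbb Z^m$ put
$$K_\beta=\{\eta\in\mathbb R^p:\ \langle a_i,\eta\rangle\le\beta_i\ \text{ for } i=1,\dots,m\}.$$
A *certificate* is a triple $(\xi,\lambda,\lambda')$ in which $\xi\in\mathbb Z^p$ is primitive, the vectors $\lambda,\lambda'\in\mathbb Q_+^m$ have at most $p$ non-zero entries each, and
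$$\sum_i\lambda_ia_i=\xi=-\sum_i\lambda_i'a_i .$$

**(3.3) Lemma.** *Suppose the $a_i$ have size at most $b$, where $b\ge\max(n,2)$. In time $(mb)^{O(n)}$ one can construct two lists, whose members have size $(2n)^{O(1)}b$:*

1. *a list of vectors $\lambda$, such that $K_\beta=\emptyset$ if and only if $\langle\lambda,\beta\rangle<0$ for one of them;*
2. *a list of certificates, such that whenever $K_\beta$ is a non-empty polytope of lattice width at most $3\omega$, one of them satisfies $\langle\lambda+\lambda',\beta\rangle\le6\omega$.*

*Proof.* By the Farkas lemma, the first list may consist of the extreme rays of the cone $\{\lambda\ge0:\sum\lambda_ia_i=0\}$. Each has at most $p+1$ non-zero entries.

For the second list, let $\Delta=p!\,2^{pb}$, which bounds all minors of the matrix with rows $a_i$. Let $K_\beta$ be as in Part 2, and put $\sigma_i(\eta)=\beta_i-\langle a_i,\eta\rangle$. For a non-zero $\xi\in\mathbb Z^p$, linear programming duality gives $\lambda,\lambda'\ge0$, each supported on a linearly independent set of the $a_i$, with $\sum\lambda_ia_i=\xi=-\sum\lambda'_ia_i$ and
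$$\operatorname{width}(K_\beta,\xi)=\langle\lambda+\lambda',\beta\rangle=\sum_i(\lambda_i+\lambda_i')\sigma_i(\eta)\quad\text{for all }\eta. \tag{3.3.1}$$
By Cramer's rule, the non-zero entries of $\lambda$ and $\lambda'$ are at least $1/\Delta$.

We can choose $\xi$ so that the width (3.3.1) is at most $3\omega$ and all these entries are at most $3\omega\Delta$. Indeed, if some $\sigma_i$ with $a_i\ne0$ vanishes on $K_\beta$, take $\xi=a_i$ and use Cramer's rule again. Otherwise each such $\sigma_i$ is at least $1/\Delta$ at some vertex. Then take $\xi$ attaining the lattice width, and evaluate (3.3.1) at these vertices.

Round the non-zero entries up to integer powers of 2, obtaining $\bar\lambda$ and $\bar\lambda'$. Over all $\beta$ there are $(mb)^{O(n)}$ possible pairs $(\bar\lambda,\bar\lambda')$, and we enumerate them. For each pair we look for a non-zero integer vector of the form
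$$\sum\mu_ia_i=-\sum\mu_i'a_i,\qquad 0\le\mu\le\bar\lambda,\quad 0\le\mu'\le\bar\lambda'.$$
The supports are linearly independent, so $\mu$ and $\mu'$ are linear functions of this vector. The search thus amounts to $2p$ integer programs in $p$ variables. If it succeeds, we scale the solution down to make the vector primitive, and record the resulting certificate.

For the pair that came from $K_\beta$ the search succeeds, since $\xi$ is a solution. Taking any $\eta\in K_\beta$, we get
$$\langle\mu+\mu',\beta\rangle=\sum(\mu_i+\mu_i')\sigma_i(\eta)\le2\sum(\lambda_i+\lambda_i')\sigma_i(\eta)\le6\omega. \qquad ∎$$

## 4. Frames and Cuts

In this section and the next, $P$ and $S$ are as in Theorem 1.6. We put
$$P_v=\{y\in\mathbb R^n:(v,y)\in P\}\qquad\text{and}\qquad D=k+n2^n.$$
Fix a positive integer $\rho$ of size $d^{O(1)}L$ with $P\subset[-\rho,\rho]^d$. We call $c\in\mathbb Z^n$ *generic* if $\langle c,\cdot\rangle$ is one-to-one on the integer points of $[-\rho,\rho]^n$. For example, $c_0=(1,M,\dots,M^{n-1})$ with $M=2\rho+1$ is generic.

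**(4.1) Definitions.** A *frame* $\mathcal F$ of *rank* $r\ge1$ consists of the following data:

- a rational polytope $Q\subset\mathbb R^k\times(\mathbb R^n)^r$, called the *domain*, whose points we write as $u=(v,z_1,\dots,z_r)$;
- affine functions $\sigma_1,\dots,\sigma_m$ of $(u,y)$ with integer coefficients, among which are those that define the condition $(v,y)\in P$.

These data define polytopes
$$K(u)=\{y\in\mathbb R^n:\ \sigma_i(u,y)\ge0\text{ for all }i\}\subset P_v.$$
We require that, for every integer $u\in Q$, the points $z_1,\dots,z_r$ be distinct vertices of the convex hull of $K(u)\cap\mathbb Z^n$.

An integer point $u\in Q$ is *empty* if $K(u)$ contains no integer points besides $z_1,\dots,z_r$. Let $e_{\mathcal F}(v)$ be the number of empty points $u$ with first component $v$.

Our initial frame $\mathcal F_0$ has rank 1, domain $P$, and $K(v,z_1)=\{y\in P_v:\langle c_0,y\rangle\le\langle c_0,z_1\rangle\}$. Here $(v,z_1)$ is empty exactly when $z_1$ minimizes $\langle c_0,\cdot\rangle$ on $P_v\cap\mathbb Z^n$. Hence
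$$e_{\mathcal F_0}=[S]. \tag{4.1.1}$$

**(4.2) Lemma.** *If $\mathcal F$ has rank greater than $2^n$, then $e_{\mathcal F}=0$.*

*Proof.* Two of the points $z_i$ are congruent modulo 2. Their midpoint is an integer point of $K(u)$ and is not a vertex of the convex hull of $K(u)\cap\mathbb Z^n$. ∎

**(4.3) Definition.** Let $c$ be generic and let $\mathcal F$ have rank $r$. The *cut* of $\mathcal F$ by $c$ produces $\mathcal F_1,\dots,\mathcal F_r$ and $\mathcal F_+$ as follows.

To get $\mathcal F_i$, add to $Q$ the inequalities $\langle c,z_i-z_l\rangle\ge1$ for all $l\ne i$, and add to $K(u)$ the inequality $\langle c,y\rangle\le\langle c,z_i\rangle$.

To get $\mathcal F_+$, which has rank $r+1$, take the domain
$$\{(u,z_{r+1}):\ u\in Q,\ z_{r+1}\in K(u),\ \langle c,z_{r+1}-z_l\rangle\ge1\text{ for }l\le r\},$$
and add to $K(u)$ the inequality $\langle c,y\rangle\le\langle c,z_{r+1}\rangle$.

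**(4.4) Lemma.** *These are frames, and $e_{\mathcal F}=e_{\mathcal F_1}+\dots+e_{\mathcal F_r}-e_{\mathcal F_+}$.*

*Proof.* In each case $K(u)$ shrinks but still contains $z_1,\dots,z_r$, so these remain vertices. In $\mathcal F_+$, the point $z_{r+1}$ is the only integer point of the new polytope that maximizes $\langle c,\cdot\rangle$, so it is a vertex too.

Fix an integer $u\in Q$. It lies in the domain of exactly one $\mathcal F_i$. Let $X$ be the set of integer points of the original $K(u)$ other than $z_1,\dots,z_r$.

If $X=\emptyset$, then $u$ contributes 1 to $e_{\mathcal F}$ and to $e_{\mathcal F_i}$, and nothing to $e_{\mathcal F_+}$.

Otherwise $u$ contributes nothing to $e_{\mathcal F}$. Let $z^*$ minimize $\langle c,\cdot\rangle$ on $X$. Then $u$ is empty in $\mathcal F_i$ if and only if $\langle c,z^*\rangle>\langle c,z_i\rangle$. A pair $(u,z_{r+1})$ is an empty point of $\mathcal F_+$ if and only if the same inequality holds and $z_{r+1}=z^*$. So the contributions to the right-hand side cancel. ∎

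We will need many cuts at once.

**(4.5) Lemma.** *Let $\mathcal F$ be a frame of rank at most $2^n$ and let $c_1,\dots,c_N$ be generic. Successive cuts give*
$$e_{\mathcal F}=\sum_{\mathcal F'}(-1)^{\operatorname{rank}\mathcal F'-\operatorname{rank}\mathcal F}\,e_{\mathcal F'},$$
*where the sum is over at most $(N+1)^{2^n}(2N4^n+1)^D$ frames of rank at most $2^n$. Each $\mathcal F'$ comes with indices $i(1),\dots,i(N)$ such that $z_{i(a)}$ maximizes $\langle c_a,\cdot\rangle$ on $K(u)$ for every $a$ and every integer $u$ in its domain. The time is this number of frames times a polynomial in $2^n$ and the input size.*

*Proof.* Cut by $c_1,\dots,c_N$ in turn. After each cut, discard the frames whose domain contains no real point and, by Lemma 4.2, those of rank greater than $2^n$. The maximizing property holds just after the cut by $c_a$. It persists because $K(u)$ only shrinks and always contains the points $z_i$.

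It remains to count the frames at any stage. There are at most $(N+1)^{2^n}$ choices for the set of steps at which the rank grew. Frames with the same choice have domains in one space, of dimension at most $D$. At the first step $a$ where two such frames differ, some function $\langle c_a,z_i-z_l\rangle$ becomes positive on one domain and negative on the other. There are at most $N4^n$ such functions, so the bound on sign vectors from Lemma 2.3 applies. ∎

## 5. Flats and Caps

In this section we cover the integer points of $K(u)$ by affine subspaces of decreasing dimension. Each subspace comes with a cap of $K(u)$ on which its defining equations hold up to a bounded error. A cut puts one of the points $z_i$ into the cap, provided the subspace still meets $K(u)$. That point then serves as the origin for slicing the subspace further.

Define integers $B_j$ by
$$B_0=0,\qquad B_{j+1}=4nB_j+24\omega+2.$$

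**(5.1) Definitions.** A *flat of level $j$* for a frame consists of a basis $w_1,\dots,w_n$ of $\mathbb Z^n$, affine functions $t_1,\dots,t_j$ of $u$ with integer coefficients, and a rational affine function $\psi(u,y)$. Writing
$$A(u)=\{y\in\mathbb R^n:\ \langle w_i,y\rangle=t_i(u)\text{ for }i\le j\},$$
we require that for every integer $u\in Q$ and every real $y\in K(u)$,
$$\psi(u,y)\ge0\quad\text{and}\quad\psi(u,y)\ge|\langle w_i,y\rangle-t_i(u)|\ \text{ for }i\le j, \tag{5.1.1}$$
$$\psi(u,y)\le B_j\quad\text{if }y\in A(u). \tag{5.1.2}$$

A *cover of level $j$* is a list of flats of level $j$ such that, for every integer $u\in Q$, the subspaces $A(u)$ together contain $K(u)\cap\mathbb Z^n$.

Flats and covers keep these properties when the domain is restricted or the frame is cut. Every frame has a cover of level 0, consisting of the standard basis with $\psi=0$.

**(5.2) Lemma.** *Let $\mathcal F$ be a frame of rank at most $2^n$, with $m$ functions $\sigma_i$ and a cover of level $j<n$ by $N$ flats. Let $b\ge d$ bound the sizes of $\rho$, of $B_n$, of the $\sigma_i$, and of the data of the flats. Then one can write*
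$$e_{\mathcal F}=\sum_{\mathcal F'}(-1)^{\operatorname{rank}\mathcal F'-\operatorname{rank}\mathcal F}\,e_{\mathcal F'},$$
*where each $\mathcal F'$ has rank at most $2^n$ and a cover of level $j+1$, with parameters*
$$N'\le(B_{j+1}+1)N,\qquad m'\le m+N,\qquad b'\le d^{O(1)}b.$$
*Moreover, for some $H=\bigl(N(mb)^n\bigr)^{O(1)}$, there are at most $H^D$ frames $\mathcal F'$, and the new inequalities in each domain take at most $H$ bits. The time is $H^D$ times a polynomial in the input size of the domain $Q$.*

*Proof.* There are three steps.

*Step 1: choosing flat directions.* Consider one flat, and put $p=n-j$. The coordinates $\eta_l=\langle w_{j+l},y\rangle$ identify $A(u)$ with $\mathbb R^p$ and its integer points with $\mathbb Z^p$. On $A(u)$ we have
$$\sigma_i(u,y)=\beta_i(u)-\langle a_i,\eta\rangle,$$
where the vectors $a_i\in\mathbb Z^p$ are constant and the $\beta_i$ are affine with integer coefficients. Apply Lemma 3.3 to the $a_i$. Form the affine functions $\langle\lambda,\beta(u)\rangle$ for the first list and $6\omega-\langle\lambda+\lambda',\beta(u)\rangle$ for the second.

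Do this for all flats, clear denominators, and split $Q$ by Lemma 2.3. On each cell, each flat falls under one of three cases.

- A function from the first list is negative. Then $K(u)\cap A(u)=\emptyset$ throughout the cell, and we delete the flat.
- Otherwise, some certificate may satisfy $\langle\lambda+\lambda',\beta(u)\rangle\le6\omega$ throughout the cell. Then we attach one such certificate to the flat.
- Otherwise, $K(u)\cap A(u)$ is non-empty and has lattice width greater than $3\omega$ for every integer $u$ in the cell. By Lemma 3.2, $K(u)$ contains an integer point different from all the $z_i$. No point of the cell is empty, and we discard the cell.

From now on we work on one of the remaining cells.

*Step 2: constructing caps.* Consider a flat with its certificate $(\xi,\lambda,\lambda')$. The functions $\phi=\sum\lambda_i\sigma_i$ and $\phi'=\sum\lambda_i'\sigma_i$ are non-negative on $K(u)$. On $A(u)$ their sum equals $\langle\lambda+\lambda',\beta(u)\rangle\le6\omega$. Put $\chi=\phi+n\psi$. Then
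$$\chi\ge\psi\ \text{ on }K(u),\qquad\chi\le6\omega+nB_j\ \text{ on }K(u)\cap A(u). \tag{5.2.1}$$

Since $\sum\lambda_ia_i=\xi$, there are an affine function $\gamma$ and rational constants $\mu_i$ such that
$$\phi(u,y)=\gamma(u)-\sum_{l=1}^p\xi_l\langle w_{j+l},y\rangle+\sum_{i=1}^j\mu_i\langle w_i,y\rangle .$$
Define the integer vector
$$w=\sum_{l=1}^p\xi_lw_{j+l}-\sum_{i=1}^j\lfloor\mu_i\rfloor w_i,$$
and let $\theta_i=\mu_i-\lfloor\mu_i\rfloor\in[0,1)$. For $y,y'\in K(u)$ we have
$$\langle w,y-y'\rangle=\phi(u,y')-\phi(u,y)+\sum_{i=1}^j\theta_i\langle w_i,y-y'\rangle.$$
By (5.1.1), $|\langle w_i,y-y'\rangle|\le\psi(u,y)+\psi(u,y')$. Therefore
$$|\langle w,y-y'\rangle|\le\chi(u,y)+\chi(u,y')\quad\text{for all }y,y'\in K(u). \tag{5.2.2}$$

Next we turn $-\chi$ into a generic direction. Write the part of $\chi$ that is linear in $y$ as $\langle g,y\rangle/\Delta$, with $g\in\mathbb Z^n$ and $\Delta$ a positive integer. Put $c=c_0-M^ng$. For real $y,z\in[-\rho,\rho]^n$ we have $|\langle c_0,y-z\rangle|<M^n$. It follows that $c$ is generic, and that for such $y$ and $z$,
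$$\langle c,y\rangle\le\langle c,z\rangle\quad\text{implies}\quad\chi(u,z)\le\chi(u,y)+1. \tag{5.2.3}$$

*Step 3: cutting and slicing.* Apply Lemma 4.5 to the vectors $c$ of all the flats. Let $\mathcal F'$ be one of the resulting frames, and let $K(u)$ now denote its polytopes.

For each flat, one of the points $z_i$, with a known index, maximizes $\langle c,\cdot\rangle$ on $K(u)$. Call it $z$. Since $z\in K(u)$, inequalities (5.2.2) and (5.2.3) give
$$|\langle w,y-z\rangle|\le2\chi(u,y)+1\quad\text{for all }y\in K(u). \tag{5.2.4}$$
By (5.2.1), on $K(u)\cap A(u)$ the right-hand side is at most
$$C=2(6\omega+nB_j)+1=B_{j+1}/2.$$

Because $\xi$ is primitive, $w_1,\dots,w_j,w$ extend to a basis of $\mathbb Z^n$. We replace the flat by $2C+1$ flats of level $j+1$, one for each integer $l$ with $|l|\le C$. They use this basis, the old functions $t_1,\dots,t_j$, and
$$t_{j+1}(u)=\langle w,z\rangle+l,\qquad\psi_{\mathrm{new}}=2\chi+1+C.$$
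Condition (5.1.1) follows from (5.2.1) and (5.2.4). Condition (5.1.2) holds because $\psi_{\mathrm{new}}\le2C=B_{j+1}$ on $K(u)\cap A(u)$. If $y$ is an integer point of $K(u)\cap A(u)$, then $\langle w,y-z\rangle$ is an integer of absolute value at most $C$. Hence the new flats form a cover.

*Complexity.* The bounds on $N'$ and $m'$ are clear from the construction. Each new datum is obtained from old data, certificates and $c_0$ by a bounded number of matrix operations in dimension $O(n)$, and by completing $\xi$ to a basis with the Euclidean algorithm. Each of these multiplies sizes by at most $d^{O(1)}$, which gives the bound on $b'$. Step 1 uses $N(mb)^{O(n)}$ affine functions. Since $2^n\le D$ and $2^n\le b^n$, the remaining bounds follow from Lemmas 2.3 and 4.5. ∎

## 6. Proofs

We can now prove the upper bounds.

*Proof of Theorem 1.6.* Start from $\mathcal F_0$ with its cover of level 0, and apply Lemma 5.2 in $n$ successive rounds. We have $B_j\le(2n)^{O(n)}$ for all $j\le n$. Hence in every round
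$$N\le2^{d^{O(1)}},\qquad m\le L+2^{d^{O(1)}},\qquad b\le d^{O(n)}L,$$
and so $H\le L^{d^{O(1)}}$. By (4.1.1), we obtain
$$[S]=\sum_{\mathcal F}(-1)^{\operatorname{rank}\mathcal F-1}e_{\mathcal F}.$$
The sum is over at most $L^{d^{O(1)}D}$ frames. Each has rank at most $2^n$, a domain of input size $L^{d^{O(1)}}$, and a cover of level $n$.

A flat of level $n$ is a single point $y_a(u)$, which is an affine function of $u$ with integer coefficients. An integer point $u$ is empty if and only if every $y_a(u)$ either lies outside $K(u)$ or equals one of the $z_l$. This is decided by the signs of the functions $\sigma_i(u,y_a(u))$ and of the coordinates of $y_a(u)-z_l$.

Split each domain by these functions, using Lemma 2.3. Let the $Q_\alpha$ be the cells whose sign vector says that $u$ is empty. Since $D\le d2^n$, the theorem follows. ∎

*Proof of Theorem 1.4.* Using the Hermite normal form, make a unimodular change of coordinates so that $T=T'\pi$, where $\pi$ is the projection onto the first $d-n$ coordinates and $T'$ is injective. The map $T'$ acts on generating functions by a monomial substitution that sends no binomial to zero. So we may assume that $T=\pi$ and $k=d-n$. If $n=0$, we use Theorem 2.1. Assume that $n\ge1$.

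*The bounded case.* If $P$ is a polytope, Theorem 1.6 gives
$$f(S;\mathbf x)=\sum_\alpha(-1)^{r_\alpha-1}f\bigl(Q_\alpha\cap\mathbb Z^{k+nr_\alpha};\ \mathbf x,1,\dots,1\bigr).$$
By Theorems 2.1 and 2.2, each term can be computed with $D=k+n2^n$ binomials in time $L^{d^{O(1)}D\log 2D}$. As $\log 2D=O(d)$, this is within the stated bound.

*The unbounded case.* Call a number or vector *small* if its size is $d^{O(1)}L$. We use the standard size bounds of Chapters 10 and 17 of [Sc86].

Write $P$ as the convex hull of $L^{O(d)}$ small points plus the cone spanned by $L^{O(d)}$ small integer vectors. Project these generators, and triangulate the cone over $\pi(P)$ in $\mathbb R^{k+1}$, which is pointed. This partitions $\pi(P)$ into $L^{d^{O(1)}}$ sets of the form
$$C=\{x+\alpha_1g_1+\dots+\alpha_pg_p:\ x\in\Sigma,\ \alpha_i>0\},\qquad p\le k.$$
Here $\Sigma$ is a relatively open simplex, the representation of each point is unique, and $g_i=\pi(r_i)$ for a small integer vector $r_i$ in the recession cone of $P$. The coefficients $\alpha_i$ are affine functions on the closure $\overline C$.

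We claim that for a suitable small positive integer $U$, and every integer $v\in C$ with $\alpha_i(v)>U$,
$$v\in S\quad\text{if and only if}\quad v-g_i\in S. \tag{6.1}$$

If $v-g_i\in S$, add $r_i$ to a preimage. Conversely, let $v=\pi(y)$ for an integer point $y$ of $P_C=P\cap\pi^{-1}(\overline C)$. By Carathéodory's theorem,
$$y=y_0+\sum_{l=1}^dn_lh_l,$$
where $y_0\in P_C$ is a small integer point, the $h_l$ are small integer vectors in the recession cone of $P_C$, and $n_l\in\mathbb Z_+$. Write $\pi(h_l)=\sum_j\alpha_{jl}g_j$. The numbers $\alpha_{jl}$ are small and non-negative, and have a small common denominator $\Delta$.

The size bounds provide a small $U$, independent of $y$, such that $\alpha_i(v)>U$ forces $\alpha_{il}>0$ and $n_l\ge\Delta$ for some $l$. Then
$$y-\Delta h_l+\Bigl(\sum_j\Delta\alpha_{jl}\,r_j-r_i\Bigr)$$
is an integer point of $P$, because the bracket is a non-negative integer combination of the $r_j$. It projects to $v-g_i$. This proves (6.1).

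For $J\subset\{1,\dots,p\}$, let $C_J$ be the part of $C$ where $U-1<\alpha_i\le U$ for $i\in J$ and $\alpha_i\le U-1$ for $i\notin J$. By (6.1),
$$f(S\cap C;\mathbf x)=\sum_J\frac{f(S\cap C_J;\mathbf x)}{\prod_{i\in J}(1-\mathbf x^{g_i})}.$$
All these series converge on a common non-empty open set, because $\pi(P)$ contains no line.

Each $C_J$ is bounded, and each point of $S\cap C_J$ has a small preimage. So we may intersect $P\cap\pi^{-1}(C_J)$ with a cube whose side length has size $d^{O(1)}L$, and replace strict inequalities by weak ones with the same integer solutions. The bounded case then computes $f(S\cap C_J;\mathbf x)$. The total number of binomials is at most $2k+n2^n\le d2^n$. ∎

*Proof of Theorem 1.3.* Apply Theorem 1.4 to $P=\mathbb R_+^d$ and $T(y)=a_1y_1+\dots+a_dy_d$, for which $n=d-1$. ∎

## 7. Lower Bounds

In this section we prove Theorem 1.5. Storing a list of numbers in a continued fraction is an idea of Nguyen and Pak [NP17c]. Using $\nu$ extra variables to choose among $2^\nu$ alternatives appears in [NP17b] and [KL+24].

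**(7.1) The problem $R$-SUM.** We are given $R$ non-empty lists of non-negative integers and a target $\tau$. We ask whether one can pick one number from each list so that the sum is $\tau$. Adding lists $\{0\}$, we assume that $R=2^\nu$ with $\nu\ge1$.

It is convenient to merge the lists. Let $G$ exceed $\tau$ and $R$ times every listed number. Add $G(R+1)^i$ to the numbers of the $i$-th list, and add $G\sum_i(R+1)^i$ to the target. Then replace each number $t$ by $2t+1$, and the target $\tau$ by $2\tau+R$.

The question becomes whether the new target $\tau$ is a sum of $R$ numbers, repetitions allowed, from a single list of odd positive integers $\tau_1,\dots,\tau_N$. Let $M$ be the least power of 2 exceeding $\tau$ and all $R\tau_i$. It then suffices to match $\tau$ modulo $M$.

Given positive integers $a<b$, call an integer $q\ge2$ *bad* if there are integers $q',p,p'$ with
$$1\le q'\le q-1,\qquad0\le aq'-bp'\le aq-bp\le b-1. \tag{7.1.1}$$
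Otherwise call $q$ *good*. Thus $q$ is good when $aq\bmod b$ is smaller than $aq'\bmod b$ for all positive $q'<q$.

**(7.2) Lemma.** *In polynomial time one can construct $a$ and $b$ for which there are exactly $N$ good numbers $q_2<\dots<q_{N+1}$, and $q_{i+1}\equiv\tau_i\pmod M$ for $i=1,\dots,N$.*

*Proof.* Put $q_0=0$ and $q_1=1$. For $i=1,\dots,N$ choose $c_i\in\{2,\dots,M+1\}$ so that
$$q_{i+1}=c_iq_i-q_{i-1}\equiv\tau_i\pmod M.$$
This is possible because $q_i$ is odd. Put $r_{N+1}=0$, $r_N=1$ and $r_{i-1}=c_ir_i-r_{i+1}$. The $q_i$ strictly increase and the $r_i$ strictly decrease with $i$. Let $a=r_1$ and $b=r_0$.

The vectors $e_i=(q_i,r_i)$ satisfy $e_{i+1}=c_ie_i-e_{i-1}$. So every pair $e_i,e_{i+1}$ is a basis of the lattice spanned by $(0,b)$ and $(1,a)$. The cones spanned by these pairs cover the non-negative quadrant.

Hence, for $q\ge1$, the lattice point $(q,\ aq\bmod b)$ is a non-negative integer combination of the $e_i$. The vector $e_0$ does not occur, since the second coordinate is less than $b$. If this point is not itself one of the $e_i$, then any $e_i$ that occurs gives a witness $q'=q_i$ that $q$ is bad.

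Conversely, let $q=q_i$ and $1\le q'<q$. The point corresponding to $q'$ involves only vectors $e_l$ with $1\le l<i$. So $aq'\bmod b>r_i=aq\bmod b$. ∎

**(7.3) Lemma.** *From an instance of $R$-SUM one can construct, in polynomial time, an integer $X\ge0$ and a rational polytope $P$ with the following property. The projection $S$ of the integer points of $P$ onto the first coordinate lies in $\{0,\dots,X\}$, and equals this set if and only if the instance has no solution. The polytope can be chosen in either of two ways:*

1. *in dimension $\nu+6$;*
2. *in dimension $O(\nu)$, with $O(\nu)$ inequalities and with all its integer points non-negative.*

*Proof.* Let $B=Mq_{N+1}+1$ and $\tau'=(\tau-2R)\bmod M$. Let $X=\lfloor(B^R-1-\tau')/M\rfloor$. As $v$ runs over $\{0,\dots,X\}$, the number $x=Mv+\tau'$ runs over all integers in $[0,B^R)$ congruent to $\tau-2R$ modulo $M$.

Let $\xi_0,\dots,\xi_{R-1}$ be the digits of $x$ in base $B$. Since $B\equiv1\pmod M$, we have $x\equiv\sum\xi_i\pmod M$. By Lemma 7.2, the instance has a solution if and only if, for some $v$, all the numbers $\xi_i+2$ are good.

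So let $S$ be the set of $v\in\{0,\dots,X\}$ for which some $\xi_i+2$ is bad. We describe it using the variables $v,q,q',p,p'$, the inequalities $0\le v\le X$ and $2\le q\le B+1$, and (7.1.1). It remains to say that $q-2$ is a digit of $x$.

For Part 1, add integer variables $h\in[0,B^R]$ and $\epsilon\in[0,1]^\nu$. Let $\delta_i(\epsilon)$ be the $\ell^1$-distance from $\epsilon$ to the binary expansion of $i$, which is affine on the cube. For $i=0,\dots,R-1$ impose
$$-3B^{2R}\delta_i(\epsilon)\le x-B^{i+1}h-B^i(q-2)\le B^i-1+3B^{2R}\delta_i(\epsilon).$$
These inequalities hold automatically unless $\epsilon$ encodes $i$. In that case they can be satisfied exactly when $q-2=\xi_i$.

For Part 2, we halve the string of digits $\nu$ times. Put $x_0=x$ and $E_l=B^{R/2^l}$. For $l=1,\dots,\nu$ add integer variables $x_l$, $\ g_l,h_l\in[0,E_l-1]$ and $\epsilon_l\in[0,1]$, subject to
$$x_{l-1}=E_lh_l+g_l,\qquad|x_l-h_l|\le B^R\epsilon_l,\qquad|x_l-g_l|\le B^R(1-\epsilon_l).$$
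The possible values of $x_\nu$ are exactly the digits of $x$, and we impose $q=x_\nu+2$. ∎

**(7.4) Lemma.** *From an instance of $R$-SUM one can construct, in polynomial time, two numerical semigroups with $O(\nu)$ generators each. The answer to the instance can be read off their numbers of gaps. It can also be read off the Frobenius number of one of them.*

*Proof.* Take the polytope from Part 2 of Lemma 7.3. Add slack variables, and one more variable to make the sum of all variables a constant. We get $O(\nu)$ equations in $y\in\mathbb Z_+^t$, where $t=O(\nu)$ and $y_1=v$.

We aggregate the equations in the standard way (compare [K83]). Add them with weights $1,G,G^2,\dots$, giving the largest weight to the equation for the sum of all variables. For a sufficiently large $G$ of polynomial size, the resulting equation $\langle\alpha,y\rangle=\beta$ has positive coefficients and $\beta\ge1$. It also bounds $\sum y_i$ independently of $G$. The errors in the original equations are then less than $G$ in absolute value, so they all vanish. Thus
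$$S=\{y_1:\ y\in\mathbb Z_+^t,\ \langle\alpha,y\rangle=\beta\}.$$

Put $Y=X+1$ and $\Lambda=\beta+X+1$. For $0\le r\le\beta$ and $0\le v\le X$ define
$$\kappa(r,v)=\min\bigl\{\xi+\eta:\ y\in\mathbb Z_+^t,\ \xi,\eta\in\mathbb Z_+,\ \langle\alpha,y\rangle+\xi=r,\ \ y_1+\eta\equiv v\ (\mathrm{mod}\ Y)\bigr\}.$$
Then $0\le\kappa(r,v)<\Lambda$, and $\kappa(\beta,v)=0$ if and only if $v\in S$.

Let $W$ be either $\beta$ or $\beta+1$, and put $a_0=WY$. Consider $t+2$ items:

| Item | Weight | Cost |
|---|---|---|
| $y_1$ | $\alpha_1+W$ | $\Lambda\alpha_1$ |
| $y_i$ for $i>1$ | $\alpha_i$ | $\Lambda\alpha_i$ |
| $\xi$ | $1$ | $\Lambda+1$ |
| $\eta$ | $W$ | $1$ |

For a combination $(y,\xi,\eta)$ of items, put $\zeta=\langle\alpha,y\rangle+\xi$. Its weight is $\zeta+W(y_1+\eta)$ and its cost is $\Lambda\zeta+\xi+\eta$.

Suppose the weight is congruent to $r+Wv$ modulo $a_0$, where $0\le r<W$ and $0\le v\le X$. Then $\zeta\equiv r\pmod W$, and $\zeta>r$ costs at least $\Lambda(r+1)$. So the least cost in this residue class is
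$$C(r,v)=\Lambda r+\kappa(r,v)<\Lambda(\beta+1).$$

Let $K=2\Lambda Y(\beta+1)^2+1$. Take the semigroup generated by $a_0$ and, for each item, the number $Ka_0\cdot\text{cost}+\text{weight}$. The generators are coprime, since one of them is congruent to 1 modulo $a_0$.

The weight of each item is at most $2a_0$ times its cost. So the least element $\mu(r,v)$ of the semigroup in the class $r+Wv$ satisfies
$$K\,C(r,v)\le\mu(r,v)/a_0\le(K+2)\,C(r,v).$$
This class contains $\lfloor\mu(r,v)/a_0\rfloor$ gaps. By the choice of $K$, dividing the total number of gaps by $K$ and rounding down gives $\sum_{r<W}\sum_vC(r,v)$. The difference between the results for $W=\beta+1$ and $W=\beta$ is $\Lambda\beta Y+\sum_v\kappa(\beta,v)$, which tells whether $S=\{0,\dots,X\}$.

Finally, let $W=\beta+1$. The Frobenius number plus $a_0$ equals $\max\mu(r,v)$. Dividing by $Ka_0$ and rounding down gives $\Lambda\beta+\max_v\kappa(\beta,v)$, which decides the same question. ∎

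*Proof of Theorem 1.5.* Suppose a Laurent polynomial in one variable is given in the form of (1.2), with any number of binomials. Its value at $x=1$ can be found in time polynomial in the length of this expression: put $x=e^t$ and add up the constant terms in $t$ of the fractions. Hence $f(S;x)$ yields $|S|$ in problem (A). Applied to $(1-x)^{-1}-f(S;x)$, the same procedure yields the number of gaps in problem (B).

By Lemmas 7.3 and 7.4, $R$-SUM therefore reduces to (A) with $d=\nu+6$, and to each version of (B) with $d\le C\nu$ for an absolute constant $C$.

For Part 1, the textbook reduction turns a 3-SAT formula with $N$ variables and clauses into a Subset Sum instance with $O(N)$ numbers. This is $R$-SUM with lists of the form $\{0,t\}$ and $R=O(N)$. We obtain instances with $L=N^{O(1)}$. Time $L^{O(2^{(1-\epsilon)d})}$ for (A) would decide the formula in time $2^{O(N^{1-\epsilon}\log N)}$. Time $L^{O(2^{d/(2C)})}$ for (B) would decide it in time $2^{O(\sqrt N\log N)}$. Both contradict SH.

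For Part 2, it suffices to recall that $R$-SUM is W[1]-hard with parameter $R$. The standard reduction is from Multicolored Clique (see [CF+15]), on vertices $1,\dots,N$. Use base $2N+1$, with one digit for each ordered pair $(i,j)$ of distinct colors.

- The list of color $i$ contains, for each vertex $w$ of that color, the number with digit $w$ in all positions $(i,j)$.
- The list of a pair $i<j$ contains, for each edge $ww'$ between these colors, the number with digits $N-w$ and $N-w'$ in positions $(i,j)$ and $(j,i)$.

A selection sums to the number with all digits $N$ exactly when it describes a clique. ∎

**Remark.** Lemma 7.3 also applies to each fixed dimension separately. Any polynomial time algorithm of degree $\gamma$ for (A) in dimension $\nu+6$ gives one of degree $O(\gamma)$ for $2^\nu$-SUM.

## 8. Further Examples and Open Questions

**(8.1) Hilbert series and Hilbert bases.** Theorem 1.4 applies directly to the semigroup generated by $d$ vectors in $\mathbb Z_+^k$. So the Hilbert series of a ring generated by $d$ monomials can be computed in time $L^{d^{O(1)}2^d}$.

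The same bound holds for the Hilbert basis of a simplicial cone in $\mathbb R^d$. As in Section 7 of [BW03], let $Q$ be a polytope whose integer points are the non-zero integer points of the parallelepiped spanned by the generators. The decomposable points are the projections of the integer points of $\{(v,y):\ v,\ y,\ v-y\in Q\}$. Here $n=d$, and we subtract the resulting generating function from $f(Q\cap\mathbb Z^d;\mathbf x)$.

**(8.2) Parametric integer programming.** Let $Q\subset\mathbb R^k$ and $P\subset\mathbb R^{k+n}$ be rational polytopes, and put $d=k+n$. Consider the sentence
$$\forall v\in Q\cap\mathbb Z^k\ \ \exists y\in\mathbb Z^n:\ (v,y)\in P,$$
studied in [K92], [ES08] and [BE+23]. We decide it in time $L^{d^{O(1)}2^n}$ by comparing $|Q\cap\mathbb Z^k|$ with the number of points in the projection of the integer points of $P\cap(Q\times\mathbb R^n)$. By Lemma 7.3, the lower bounds for (A) hold for this decision problem already when $k=1$.

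**(8.3) What remains open.** Theorem 1.5 is conditional, and it bounds the running time, not the number of binomials. We do not know whether $2^{o(d)}$ binomials can suffice, even in a formula whose length is a polynomial of much higher degree. Lower bounds of this kind appear to be difficult: even for the set of squares, the result of [NP17a] is conditional. We also do not know the correct base of the exponential for the Frobenius problem. Under SH it lies between $2^\delta$ and 2.
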